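\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{ass}[lem]{Assumption}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\IMG}{\mathrm{IMG}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Rist}{\mathrm{Rist}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\RS}{\widehat{\mathbb{C}}}

\title{Just-infiniteness and Property FW for iterated monodromy groups
of maps without periodic critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
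\maketitle

\begin{abstract}
The iterated monodromy group of a Thurston map records how loops permute
the iterated preimages of a point. We prove that if the map has a
hyperbolic orbifold and no periodic critical point, then this group is a
just-infinite branch group, and all its subgroups of finite index have
finite abelianization. Neither expansion nor rationality is assumed.
With a criterion of Matte Bon, Nekrashevych and Zheng, this decides
Property FW for all postcritically finite rational maps whose Julia set
is the sphere: the group has Property FW if and only if the map is not a
Latt\`es map. The proof combines genus estimates for fiber products of
iterates with a weak Lefschetz theorem.
\end{abstract}

\noindent\textbf{Mathematics Subject Classification 2020:} Primary 20E08;
Secondary 20F65, 37F10, 14F35.\\
\textbf{Key words and phrases:} iterated monodromy group, Thurston map,
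branch group, just-infinite group, Property FW, weak Lefschetz theorem.

\section{Introduction and main results}

This paper concerns the quotients and the finite index subgroups of
groups attached to branched coverings of the sphere. We begin with the
coverings.

\begin{defi}[Thurston map]
An orientation-preserving branched covering $f:S^2\to S^2$ of degree
$d\ge2$ is a \emph{Thurston map} if its \emph{postcritical set}
$P=\{f^n(z)\mid n\ge1,\ \deg(f,z)>1\}$ is finite. For $y\in S^2$ put
\[
\nu(y)=\mathrm{lcm}\{\deg(f^n,z)\mid n\ge0,\ f^n(z)=y\}.
\]
The orbifold of $f$ is \emph{parabolic} if
$\deg(f,y)\nu(y)=\nu(f(y))$ for all $y$, and \emph{hyperbolic} otherwise.
\end{defi}

The number $\deg(f,y)\nu(y)$ always divides $\nu(f(y))$, and $\nu=1$ off
$P$. A rational Thurston map has no periodic critical point exactly when
its Julia set is the Riemann sphere $\RS$. Among these rational maps, the
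ones with a parabolic orbifold are the Latt\`es maps. See \cite{BM} for
these facts.

\begin{defi}[Iterated monodromy group]
Fix $t\in S^2\setminus P$. Joining each point to its image turns
$T=\bigsqcup_{n\ge0}f^{-n}(t)$ into a rooted $d$-ary tree. The group
$\Pi=\pi_1(S^2\setminus P,t)$ acts on $T$ by lifting of loops. Its image
in $\Aut(T)$ is the \emph{iterated monodromy group} $\IMG(f)$.
\end{defi}

The standard reference is \cite{Nek}. Questions about the quotients of
these groups go back to Bartholdi, Grigorchuk and Nekrashevych
\cite{BGN}, who asked when they are just non-solvable. Such questions are
usually approached through the following notions (see \cite{Gri}).

\begin{defi}[Branch, just-infinite]
Let $G\le\Aut(T)$ be transitive on every level. For a vertex $v$, let
$\Rist(v)$ consist of the elements of $G$ that move only descendants of
$v$. Let $\Rist(n)$ be the product of these groups over the $n$-th level.
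Then $G$ is a \emph{branch group} if every $\Rist(n)$ has finite index in
$G$. An infinite group is \emph{just-infinite} if all its proper
quotients are finite.
\end{defi}

Branching has mostly been studied by computing with explicit wreath
recursions. This was done for quadratic polynomials in \cite{GZ,GSS,BN}.
Hlushchanka and Meyer \cite[Appendix A.2]{HM} showed in this way that the
group of one particular rational map with Julia set $\RS$ is regular
branch. For the closure of $\IMG(f)$ in $\Aut(T)$, with $f$ rational, it
was recently shown in \cite{Sec} that the group is branch provided that
all its open subgroups have finite abelianization.

The two properties have gained further interest from work of Matte Bon,
Nekrashevych and Zheng \cite{MNZ}. A finitely generated group has
\emph{Property FW} if all its infinite Schreier graphs are one-ended, or
equivalently if each of its cellular actions on a CAT(0) cube complex has
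a fixed point \cite{Cor}. They proved the following criterion. We refer
to \cite{Nek,MNZ} for the terminology, which is needed only in the proof
of Corollary \ref{FW}.

\begin{thm}[{\cite[Corollary 3]{MNZ}}]\label{mnz}
A finitely generated, contracting, self-replicating branch group $G$ has
Property FW if and only if it is just-infinite and its limit $G$-space
has no local cut point.
\end{thm}

They also determined the rational maps for which the condition on cut
points holds. The maps with Julia set $\RS$ are among them. They checked
the branch and just-infinite conditions for the Sierpi\'nski carpet group
by computation, and pointed out that these conditions lack a conceptual
interpretation. We give one for all maps without periodic critical
points. Except in Corollary \ref{FW} and Section \ref{secex}, we work
under the following assumption.

\begin{ass}\label{ass}
$f$ is a Thurston map with a hyperbolic orbifold and no periodic critical
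point, and $G=\IMG(f)$.
\end{ass}

Here is our main result.

\begin{thm}\label{main}
\begin{enumerate}
\item Every subgroup of finite index in $G$ has finite abelianization.
\item $G$ is a branch group.
\item $G$ is just-infinite.
\end{enumerate}
The same three statements hold for the closure of $G$ in $\Aut(T)$,
regarded as a profinite group.
\end{thm}

\begin{cor}\label{FW}
Let $f$ be a postcritically finite rational map of degree at least two
whose Julia set is $\RS$. Then $\IMG(f)$ has Property FW if and only if
$f$ is not a Latt\`es map.
\end{cor}

Neither condition in Assumption \ref{ass} can be dropped; see Section
\ref{secex}. We do not treat maps with periodic critical points, so
rational maps with carpet Julia sets are not covered.

Theorem \ref{main} depends on the next result, which says that two
different backward orbits eventually move independently. If a loop
$a\in\Pi$ fixes a vertex $v$, then its lift at $v$ is again a loop in
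$S^2\setminus P$. This defines a homomorphism $\psi_v$ from the
stabilizer $\Pi_v$ onto $\Pi$.

\begin{thm}\label{main2}
Let $\xi\ne\eta$ be rays of $T$ starting at the root, and let $v,w$ be
their vertices on level $n$. For all large $n$, the image of
\[
(\psi_v,\psi_w):\Pi_v\cap\Pi_w\to\Pi\times\Pi
\]
has finite index.
\end{thm}

To prove it, we show that the component of the curve
$\{f^n(y)=f^n(y')\}$ through $(v,w)$ has a genus much larger than its
degree. A weak Lefschetz theorem, of the kind found by Nori \cite{Nor}
and extended by Napier and Ramachandran \cite{NR}, then applies. A second
genus estimate controls the abelianizations. Commutator arguments turn
these two facts into Theorem \ref{main}.

The paper is arranged in the following way. Section \ref{secper} shows
that a ray is determined by the peripheral loops that act trivially near
it. Section \ref{secgen} contains the two genus estimates. Theorems
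\ref{main} and \ref{main2} and Corollary \ref{FW} are proved in Section
\ref{secpf}, and Section \ref{secex} gives examples. Appendix
\ref{app} proves the form of the weak Lefschetz theorem that we use.

\subsection{Notation}
\begin{itemize}
\item Groups act on the left, and $[g,h]=ghg^{-1}h^{-1}$. The lower
central series of $H$ is $\gamma_1H=H$, $\gamma_{j+1}H=[\gamma_jH,H]$,
and $H^\ab=H/\gamma_2H$.
\item As in \cite[Section 5.2]{Nek}, we choose connecting paths and
identify $T$ with the set of finite words over an alphabet $X$ of $d$
letters. For $v\in X^n$, the map $f^n$ identifies
$\pi_1(S^2\setminus f^{-n}(P),v)$ with $\Pi_v$. The surjection
$\psi_v:\Pi_v\to\Pi$ is induced by the inclusion into $S^2\setminus P$
and the connecting path from $t$ to $v$. It satisfies
$a(vu)=v\,\psi_v(a)(u)$. The action is transitive on each level.
\item $\partial T$ is the Cantor set of rays, that is, of infinite words.
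We write $\xi|n$ for the prefix of length $n$ of $\xi$, and $[v]$ for the
set of rays with prefix $v$. For $A\subset\Pi$, $\Fix(A)$ is the set of
rays fixed by every element of $A$.
\item $G_v$ is the stabilizer of $v$ in $G$, and
$\St(n)=\bigcap_{v\in X^n}G_v$. The induced surjection $G_v\to G$ is also
called $\psi_v$. Its kernel $K_v$ is the pointwise stabilizer of $[v]$.
Note that $K_v$ commutes with $\Rist(v)$, that $K_v\subset K_{vu}$, and
that for every subgroup $M\le G$,
\begin{equation}\label{comp}
\psi_{vu}(M\cap G_{vu})=\psi_u\bigl(\psi_v(M\cap G_v)\cap G_u\bigr).
\end{equation}
\end{itemize}

\section{Peripheral loops}\label{secper}

The aim of this section is Proposition \ref{sep}. It is the only place
where hyperbolicity of the orbifold is essential.

\begin{defi}[Peripheral]
A \emph{meridian} of $p\in P$ is an element of $\Pi$ represented by a
loop that follows a path towards $p$, goes once around a small positively
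oriented circle about $p$, and returns along the same path. An element is
\emph{peripheral} if it equals $c^k$ for a meridian $c$ and some $k\ge0$.
We denote the set of peripheral elements by $\Per$, and put
\[
\Per_v=\{a\in\Per\mid a\text{ fixes }[v]\text{ pointwise}\},\qquad
\Per_\xi=\bigcup_{n\ge0}\Per_{\xi|n}.
\]
\end{defi}

The set $\Per$ is invariant under conjugation, and
$\Per_{h\xi}=h\Per_\xi h^{-1}$.

Let $c$ be a meridian of $p$. Its cycles on $X^n$ correspond to the
points $y\in f^{-n}(p)$, and the cycle of $y$ has length
$m=\deg(f^n,y)$. For $v$ in this cycle,
\begin{equation}\label{mer}
\psi_v(c^m)\text{ is a meridian of $y$ if $y\in P$, and }
\psi_v(c^m)=1\text{ if $y\notin P$.}
\end{equation}
The description of the cycles shows that the image of $c$ in $G$ has
order $\nu(p)$.

\begin{lem}\label{basic}
\begin{enumerate}
\item Peripheral elements have finite order in $G$.
\item $\psi_v(\Per\cap\Pi_v)=\Per$ for every vertex $v$.
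\item There is $b<\infty$ such that, for all $a\in\Per$ and $n\ge0$, at
most $b$ vertices $v\in X^n$ satisfy both $av=v$ and $\psi_v(a)\ne1$.
\item For some $x\in X$, some element of $\Per_x$ acts nontrivially on
$\partial T$.
\end{enumerate}
\end{lem}

\begin{proof}
An orbit of $f$ meets each critical point at most once. Hence every
$\deg(f^n,y)$ divides the product $\Delta$ of the local degrees at the
critical points. This gives (1). By \eqref{mer}, it also gives (3) with
$b=\Delta\cdot\#P$.

One inclusion in (2) follows from \eqref{mer}. For the other, let
$v\in X^n$. After moving its base point to $v$, a meridian of $p\in P$
can be perturbed to avoid $f^{-n}(P)$. Its image under $f^n$ is then a
power of a meridian of $f^n(p)$, and $\psi_v$ sends this power to the
given meridian.

For (4), choose $y$ such that $k=\deg(f,y)\nu(y)$ is a proper divisor of
$\nu(f(y))$. Then $f(y)\in P$. Let $c$ be a meridian of $f(y)$, and let
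$x\in X$ lie in the cycle of $y$. Then $c^k$ is nontrivial in $G$, while
$c^k\in\Per_x$ by \eqref{mer}.
\end{proof}

\begin{lem}\label{open}
Let $H\le\Pi$ have finite index. Then every closed $H$-invariant subset
of $\partial T$ is open. In particular, all $H$-orbits in $\partial T$
are infinite.
\end{lem}

\begin{proof}
The closure $\overline G$ of $G$ is a compact group that acts
transitively on $\partial T$. The closure of the image of $H$ has finite
index in $\overline G$. So it has finitely many orbits, which are compact
and therefore open. A closed $H$-invariant set is a union of such orbits.
\end{proof}

\begin{lem}\label{fix}
If $\xi\in\Fix(\Per_\eta)$, then $\Per_\eta\subset\Per_\xi$.
\end{lem}

\begin{proof}
For a prefix $w$ of $\eta$, the set $\Fix(\Per_w)$ is closed and
$\Pi_w$-invariant. By Lemma \ref{open} it is a neighborhood of $\xi$.
\end{proof}

\begin{prop}\label{sep}
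If $\xi\ne\eta$, then $\Per_\xi\ne\Per_\eta$.
\end{prop}

\begin{rem}
This is an analogue of the recognizability of aperiodic substitutions,
due to Moss\'e \cite{Mos} and Solomyak \cite{Sol}.
\end{rem}

\begin{proof}
Write $\xi\sim\eta$ if $\Per_\xi=\Per_\eta$. By Lemma \ref{fix}, this
holds exactly when $\xi\in\Fix(\Per_{\eta|n})$ and
$\eta\in\Fix(\Per_{\xi|n})$ for all $n$. Hence $\sim$ is a closed
equivalence relation. It is invariant under $G$, and so under
$\overline G$. Therefore all its classes have the same cardinality
$\kappa$.

A peripheral element $a$ lies in $\Per_{v\xi}$ if and only if $av=v$ and
$\psi_v(a)\in\Per_\xi$. With Lemma \ref{basic} (2) this gives
\begin{equation}\label{shift}
v\xi\sim v\eta\iff\xi\sim\eta.
\end{equation}
Suppose that $\kappa>1$. Removing the common prefix of two distinct
equivalent rays, we find $x\xi\sim y\eta$ with distinct letters $x,y$. By
\eqref{shift}, their class has $\kappa$ elements in $[x]$ and $\kappa$
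elements in $[y]$. Thus $\kappa$ is infinite.

Let $C$ be the class of a ray $\xi$. Choose $n$ such that
$V=\{\eta|n\mid\eta\in C\}$ has more than $b$ elements, and put
$H=\bigcap_{v\in V}\Pi_v$. We claim that
\[
\Per\cap H=\Per_\xi.
\]
Elements of $\Per_\xi$ fix every ray in $C$, so they lie in $H$.
Conversely, let $a\in\Per\cap H$. By Lemma \ref{basic} (3) there is
$\eta\in C$ with $\psi_{\eta|n}(a)=1$. Hence $a\in\Per_\eta=\Per_\xi$.

By the claim, $H$ normalizes $\Per_\xi$, so $C$ is $H$-invariant. By
Lemma \ref{open} it contains some set $[v]$. Now \eqref{shift} shows that
all rays are equivalent. This contradicts Lemma \ref{basic} (4).
\end{proof}

\section{Genus estimates}\label{secgen}

A finite transitive $\Pi$-set $\Omega$ determines a closed connected
surface $S_\Omega$ and a covering $S_\Omega\to S^2$ branched only over
$P$. The points above $p\in P$ correspond to the cycles of any meridian
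of $p$. We write $g(\Omega)$ for the genus of $S_\Omega$. For
$\Omega=X^n$ the covering is $f^n:S^2\to S^2$.

An equivariant map $\pi:\Omega\to\Omega'$ induces a branched covering
$S_\Omega\to S_{\Omega'}$ whose local degrees are ratios of cycle
lengths. Let $r(\pi)$ be its total ramification, the sum of the local
degrees minus one. The Riemann--Hurwitz formula reads
\begin{equation}\label{RH}
2g(\Omega)-2=\frac{\#\Omega}{\#\Omega'}\bigl(2g(\Omega')-2\bigr)+r(\pi).
\end{equation}
Both of our estimates come from the following count.

\begin{lem}\label{count}
Let $\pi:\Omega\to\Omega'$ and $\sigma:\Omega\to\Omega_0$ be equivariant
maps of finite transitive $\Pi$-sets. Let $\omega_0\in\Omega_0$, and let
$a=c^k$ with $c$ a meridian and $k\ge1$. Suppose that $a\omega\ne\omega$
and $a\pi(\omega)=\pi(\omega)$ for every
$\omega\in\sigma^{-1}(\omega_0)$. Then
\[
r(\pi)\ge\frac{\#\Omega}{2k\,\#\Omega_0}.
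\]
\end{lem}

\begin{proof}
Consider a cycle of $c$ that meets $\sigma^{-1}(\omega_0)$. Let $\ell$ be
its length and $\ell'$ the length of its image under $\pi$. Then $\ell'$
divides both $\ell$ and $k$, while $\ell$ does not divide $k$. So
$\ell\ge2\ell'$, and the cycle contributes
$\ell/\ell'-1\ge\ell/(2k)$ to $r(\pi)$. The lengths of these cycles add
up to at least $\#\sigma^{-1}(\omega_0)=\#\Omega/\#\Omega_0$.
\end{proof}

\begin{prop}\label{large}
Let $\xi\ne\eta$, and let $\Omega_n$ be the orbit of $(\xi|n,\eta|n)$ in
$X^n\times X^n$. Let $e_n=\#\Omega_n/d^n$ be the common degree of the two
projections $S_{\Omega_n}\to S_{X^n}$. Then
$(2g(\Omega_n)-2)/e_n\to\infty$.
\end{prop}

\begin{proof}
By Proposition \ref{sep} and Lemma \ref{fix}, after exchanging the rays
if necessary, some $a=c^k\in\Per_\eta$ moves $\xi$. Fix $m$ such that
$a\in\Per_{\eta|m}$ and $a$ moves $\xi|m$. For $n\ge m$, apply Lemma
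\ref{count} to the second projection $\pi:\Omega_n\to X^n$, the
truncation $\sigma:\Omega_n\to\Omega_m$ and the point $(\xi|m,\eta|m)$.
By \eqref{RH},
\[
\frac{2g(\Omega_n)-2}{e_n}\ge\frac{d^n}{2k\,\#\Omega_m}-2.\qedhere
\]
\end{proof}

\begin{prop}\label{zero}
Let $H\le\Pi$ have finite index and contain $\Per_\xi$ for some ray
$\xi$. Then $g(\Pi/H)=0$.
\end{prop}

\begin{proof}
We first show that some element of $\Per\cap H$ moves $\xi$. Otherwise
$\Fix(\Per\cap H)$ is a neighborhood of $\xi$ by Lemma \ref{open}, so
that $\Per\cap H=\Per_\xi$. Then $\Per_{h\xi}=\Per_\xi$ for all $h\in H$.
Since the orbit $H\xi$ is infinite, this contradicts Proposition
\ref{sep}. So we can fix $a=c^k\in\Per\cap H$ and $m$ such that $a$ moves
$\xi|m$.

For $n\ge m$, let $\Omega_n$ be the orbit of $(H,\xi|n)$ in
$(\Pi/H)\times X^n$. We claim that $S_{\Omega_n}\to S_{X^n}=S^2$ is
branched only over $P$. It suffices to consider a point of $S_{\Omega_n}$
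above some $y\in f^{-n}(P)\setminus P$. It corresponds to a cycle of a
meridian $c'$ of $f^n(y)$. After conjugating $c'$, we may assume that
this cycle contains $(H,\xi|n)$. Put $j=\deg(f^n,y)$. By \eqref{mer} we
have $(c')^j\in\Per_{\xi|n}\subset H$. So the cycle has length $j$, and
the point is unramified.

This covering has degree at most $[\Pi:H]$. By the claim and \eqref{RH},
\[
2g(\Omega_n)-2\le[\Pi:H]\cdot\#P\qquad\text{for all }n\ge m.
\]
On the other hand, apply Lemma \ref{count} to the projection
$\pi:\Omega_n\to\Pi/H$, the truncation $\Omega_n\to\Omega_m$ and the
point $(H,\xi|m)$. It gives $r(\pi)\ge d^n/(2k\,\#\Omega_m)$. If
$g(\Pi/H)\ge1$, then \eqref{RH} yields $2g(\Omega_n)-2\ge r(\pi)$, which
is impossible for large $n$.
\end{proof}

For a normal subgroup $G_1$ of finite index in $G$, put
$V(G_1)=G_1^\ab\otimes\R$. Conjugation makes this a finite-dimensional
representation of the finite group $G/G_1$.

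\begin{cor}\label{nofix}
For every such $G_1$ there is $n$ such that, for each word $v$ of length
at least $n$, the group $K_v$ fixes no nonzero vector of $V(G_1)$.
\end{cor}

\begin{proof}
Fix a ray $\xi$. Let $G_2$ be generated by $G_1$ and the image of
$\Per_\xi$, and let $H$ be the preimage of $G_2$ in $\Pi$. By Proposition
\ref{zero}, $H$ is the fundamental group of a punctured sphere. So it is
generated by loops around the punctures, which are peripheral elements.
By Lemma \ref{basic} (1), $G_2$ is generated by elements of finite order.
Since $G_2/G_1$ is finite, the transfer identifies the $G_2$-fixed
subspace of $V(G_1)$ with $G_2^\ab\otimes\R=0$.

The images of the sets $\Per_{\xi|n}$ in $G/G_1$ increase with $n$ and so
stabilize. Hence $K_v$ has no nonzero fixed vector for some prefix $v$ of
$\xi$. This property passes to descendants of $v$, and compactness of
$\partial T$ finishes the proof.
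\end{proof}

\section{Proof of main results}\label{secpf}

We use the following weak Lefschetz theorem, proved in Appendix
\ref{app}.

\begin{prop}\label{lef}
Let $Q\subset\RS$ be finite with $\#Q\ge3$, and let $Y$ be a compact
connected Riemann surface of genus $g$. Let $A,B:Y\to\RS$ be nonconstant
holomorphic maps such that $(A,B)$ is injective off a finite set. Put
$Y^\circ=Y\setminus(A^{-1}(Q)\cup B^{-1}(Q))$. If
\begin{equation}\label{ample}
2g-2>(\deg A+\deg B)(\#Q-2),
\end{equation}
then the image of $\pi_1(Y^\circ)$ in
$\pi_1(\RS\setminus Q)\times\pi_1(\RS\setminus Q)$ has finite index.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $Y=S_{\Omega_n}$ be as in Proposition \ref{large}, with its two
projections $A,B:Y\to S_{X^n}=S^2$. Choose a complex structure on the
base sphere and pull it back to $S_{X^n}$ and to $Y$. Then $A$ and $B$
are holomorphic maps of degree $e_n$ to a Riemann sphere. The pair $(A,B)$
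is injective away from the fibers over $P$, because
$\Omega_n\subset X^n\times X^n$.

Take $Q=P\subset S_{X^n}$. We have $\#P\ge3$, since the orbifold is
hyperbolic. By Proposition \ref{large}, \eqref{ample} holds for large
$n$. The group $\Pi_v\cap\Pi_w$ is the fundamental group of $Y$ minus all
fibers over $P$. Since $f^n(P)\subset P$, it maps onto $\pi_1(Y^\circ)$.
The composition of this map with $(A_*,B_*)$ is $(\psi_v,\psi_w)$, so
Proposition \ref{lef} gives the result.
\end{proof}

The rest of the argument takes place in $G$.

\begin{defi}[Full]
A subgroup $M\le G$ is \emph{full at} a ray $\xi$ if
$\psi_v(M\cap G_v)$ has finite index in $G$ for some prefix $v$ of $\xi$.
\end{defi}

By \eqref{comp}, this finite index condition passes from $v$ to all its
descendants. Fullness also passes to subgroups of finite index in $M$.

\begin{lem}\label{meet}
Let $M_1,M_2$ be normal subgroups of some $L\le G$. If both are full at
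$\xi$, then so is $M_1\cap M_2$.
\end{lem}

\begin{proof}
Choose a prefix $v$ of $\xi$ and a normal subgroup $G_1$ of finite index
in $G$ that lies in $\psi_v(M_i\cap G_v)$ for $i=1,2$. Since
$[M_1,M_2]\subset M_1\cap M_2$, the group
$\psi_v(M_1\cap M_2\cap G_v)$ contains $D=[G_1,G_1]$. By \eqref{comp}, it
is enough to show that $\psi_u(D\cap G_u)$ has finite index in $G$ for
every long word $u$.

Let $u$ be long enough for Corollary \ref{nofix}, and let
$\varphi:G_1\to V=V(G_1)$ be the natural map. For $k\in K_u$ and
$h\in G_1\cap G_u$ we have
\[
[k,h]\in K_u\cap G_1,\qquad \varphi([k,h])=(k-1)\varphi(h).
\]
The vectors $\varphi(h)$ span $V$. Moreover
$\sum_{k\in K_u}(k-1)V=V$, because $K_u$ acts through a finite group and
has no nonzero fixed vector. Hence $\varphi(K_u\cap G_1)$ spans $V$. As
$G_1^\ab$ is finitely generated, $D(K_u\cap G_1)$ has finite index in
$G$. Its intersection with $G_u$ is $(D\cap G_u)(K_u\cap G_1)$, and
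$\psi_u$ maps this group onto $\psi_u(D\cap G_u)$.
\end{proof}

\begin{prop}\label{nil}
For every vertex $x$, the group $R_x=\psi_x(\Rist(x))$ is normal in $G$,
and $G/R_x$ is virtually nilpotent.
\end{prop}

\begin{rem}
The last step of the proof is a commutator argument familiar from the
theory of subdirect products; see \cite{BHMS}.
\end{rem}

\begin{proof}
Normality holds because $\Rist(x)$ is normal in $G_x$ and $\psi_x$ is
onto.

Let $\xi\in[x]$. By Theorem \ref{main2}, each $\eta\notin[x]$ has a
prefix $w$ such that $K_w$ is full at $\xi$. Indeed, a subgroup of finite
index in $G\times G$ meets $G\times\{1\}$ in a subgroup of finite index.
Cover the compact set $\partial T\setminus[x]$ by finitely many of these
sets $[w_1],\dots,[w_s]$, and put $L=\bigcap_iG_{w_i}$. The groups
$K_{w_i}\cap L$ are normal in $L$ and full at $\xi$. By Lemma \ref{meet}
their intersection is full at $\xi$, and it lies in $\Rist(x)$.

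Thus $\Rist(x)$ is full at every point of $[x]$. By compactness and
\eqref{comp}, there is $m$ such that $\psi_u(R_x\cap G_u)$ has finite
index in $G$ for all $u\in X^m$. Put $N_u=K_u\cap\St(m)$. This is the
kernel of $\psi_u$ on $\St(m)$, so $(R_x\cap\St(m))N_u$ has finite index
in $G$. Let $G_0$ be the intersection of these $d^m$ subgroups.

List $X^m$ as $u_1,\dots,u_q$. Modulo $R_x$, a commutator
$[\cdots[g_1,g_2],\dots,g_q]$ of elements of $G_0$ equals one in which
each $g_i$ is replaced by an element of $N_{u_i}$. The groups $N_u$ are
normal in $\St(m)$, so the latter commutator lies in
$\bigcap_uN_u=\{1\}$. Hence $\gamma_qG_0\subset R_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Suppose that the statement fails. Passing to a normal core, we find a
normal subgroup $G_1$ of finite index with $V=V(G_1)\ne0$. Let
$\varphi:G_1\to V$ be the natural map, and take $n$ from Corollary
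\ref{nofix}.

Let $w\in X^n$. Since $\Rist(w)$ commutes with $K_w$, the vectors in
$\varphi(\Rist(w)\cap G_1)$ are fixed by $K_w$, so they vanish. The
$[G:G_1]$-th power of any element of $\Rist(n)$ is a product of elements
of the groups $\Rist(w)\cap G_1$. Therefore
\begin{equation}\label{kill}
\varphi(\Rist(n)\cap G_1)=0.
\end{equation}

By Proposition \ref{nil}, there are a normal subgroup $G_0$ of finite
index in $G$ and an integer $q$ with $\gamma_qG_0\subset R_w$ for all
$w\in X^n$. For $j\ge1$ put
\[
H_j=\{g\in G_1\cap\St(n)\mid
\psi_w(g)\in\gamma_jG_0\text{ for all }w\in X^n\}.
\]
These are normal subgroups of $G$. The group $H_1$ has finite index, so
$\varphi(H_1)\ne0$. On the other hand $H_q\subset\Rist(n)$, so
$\varphi(H_q)=0$ by \eqref{kill}. Choose $j$ with $\varphi(H_j)\ne0$ and
$\varphi(H_{j+1})=0$, and let $W\subset V$ be the span of
$\varphi(H_j)$.

Let $E_w$ be a copy of $(\gamma_jG_0/\gamma_{j+1}G_0)\otimes\R$ for each
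$w\in X^n$, and put $E=\bigoplus_wE_w$. We regard
$\prod_w\gamma_jG_0$ as a subgroup of $\Aut(T)$, the factor of $w$ acting
on $[w]$. Conjugation then defines a linear action of $G$ on $E$. The
group $H_1$ acts trivially on $E$, and $K_w$ acts trivially on $E_w$.

The maps $\psi_w$ embed $(H_j/H_{j+1})\otimes\R$ equivariantly in $E$,
and $\varphi$ maps this space equivariantly onto $W$. By Maschke's
theorem for $G/H_1$, the latter map extends to an equivariant surjection
$E\to W$. It is nonzero on some $E_w$. So $K_w$ fixes a nonzero vector of
$V$, contrary to the choice of $n$.

(2) The group $G/R_w$ is finitely generated and virtually nilpotent. If
it were infinite, a subgroup of finite index would map onto $\Z$, against
(1). So every $R_w$ has finite index in $G$. The maps $\psi_w$ embed
$\St(n)$ in $G^{X^n}$ and send $\Rist(n)$ onto $\prod_wR_w$. Hence
$\Rist(n)$ has finite index in $G$.

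(3) We follow the standard argument from \cite{Gri}. Let $N$ be a normal
subgroup containing an element $g\ne1$, and let $v\in X^n$ be moved by
$g$. For $r,s\in\Rist(v)$ we have $[r,s]=[[r,g],s]\in N$. By transitivity
on $X^n$, the group $N$ contains $[\Rist(n),\Rist(n)]$. This subgroup has
finite index by (1) and (2).

It remains to treat $\overline G$. If $U\le\overline G$ is open, then
$U\cap G$ is dense in $U$ and has finite abelianization, which gives (1).
The closure of $\Rist(n)$ has finite index in $\overline G$, which gives
(2). Finally, the argument for (3) shows that a nontrivial closed normal
subgroup of $\overline G$ contains the closure of
$[\Rist(n),\Rist(n)]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{FW}]
If $f$ is not a Latt\`es map, then Assumption \ref{ass} holds. The group
$\IMG(f)$ is finitely generated, self-replicating and contracting
\cite[Section 6.4]{Nek}. Since the Julia set is $\RS$, the limit
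$G$-space is a surface and has no local cut point
\cite[Section 5]{MNZ}. Theorems \ref{main} and \ref{mnz} give Property
FW.

If $f$ is a Latt\`es map, then $\IMG(f)$ is virtually $\Z^2$. It does not
have Property FW, because this property passes to subgroups of finite
index and to quotients \cite{Cor}.
\end{proof}

\section{Examples}\label{secex}

Consider the rational maps
\[
f_m(z)=1-\frac{2}{z^{2m}},\qquad m\ge1.
\]
The critical points are $0$ and $\infty$, both of local degree $2m$, and
$0\mapsto\infty\mapsto1\mapsto-1\mapsto-1$. No critical point is
periodic. We have $\nu(\infty)=2m$ and $\nu(\pm1)=4m^2$.

For $m\ge2$, the point $-1$ has a preimage $y$ that is neither critical
nor postcritical. Then $\deg(f_m,y)\nu(y)=1\ne\nu(-1)$, so the orbifold
is hyperbolic. Hence $\IMG(f_m)$ is a just-infinite branch group with
Property FW.

The map $f_1$ is a Latt\`es map. Its group is virtually $\Z^2$, so
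Theorem \ref{main} fails without hyperbolicity. The polynomial $z^2-1$
has a hyperbolic orbifold and periodic critical points. Its group has
abelianization $\Z^2$ \cite{GZ}, so the theorem also fails without the
condition on critical points.

\appendix
\section{A weak Lefschetz theorem}\label{app}

Here we prove Proposition \ref{lef}. It is a variant of Nori's theorem
\cite{Nor}. The method, which bounds the degree of a covering by the
dimension of a space of sections near a positive curve, is that of Napier
and Ramachandran \cite{NR}. In our setting classical Poincar\'e series
provide the sections.

Put $M^\circ=(\RS\setminus Q)^2$ and $\Lambda=\pi_1(M^\circ)$. Let
$S\le\Lambda$ be the image of $\pi_1(Y^\circ)$, and let
$U^\circ\to M^\circ$ be the connected covering corresponding to $S$. We
write $\mathcal K$ for canonical bundles, in additive notation.

\begin{lem}\label{finite}
There are a connected complex surface $U$ and a smooth divisor
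$D_U\subset U$ with $U\setminus D_U=U^\circ$, such that every holomorphic
line bundle on $U$ has a finite-dimensional space of sections.
\end{lem}

\begin{proof}
Start from $\RS\times\RS$ and the divisor
$(Q\times\RS)\cup(\RS\times Q)$. Repeatedly blow up the nodes of the
reduced total transform that are hit by $Y$. Suppose that a point of $Y$
hits a node, and that the two local coordinates vanish there to orders
$(i,j)$. After the blow-up it hits a smooth point of the divisor if
$i=j$. Otherwise it hits a node with orders $(i,j-i)$ or $(i-j,j)$. So
the process stops.

We obtain a surface $M$, a reduced divisor $D$ with
$M\setminus D=M^\circ$, and a holomorphic map $\alpha:Y\to M$ that avoids
the nodes of $D$. Under the blow-up of a node, the new log canonical
bundle is the pull-back of the old one. Hence
\begin{equation}\label{logdeg}
\deg\alpha^*(\mathcal K_M+D)=(\deg A+\deg B)(\#Q-2).
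\end{equation}

The restriction of $\alpha$ to $Y^\circ$ lifts to $U^\circ$. Around the
points of $\alpha(Y)\cap D$ choose disjoint bidisks, with coordinates
$(s,\tau)$ in which $D=\{s=0\}$. For $y\in Y\setminus Y^\circ$, the lift
sends a small punctured disk about $y$ into one component of the preimage
of such a set $\{s\ne0\}$. A small loop about $y$ winds a nonzero number
of times around $\{s=0\}$ and lifts to a closed loop. So the component is
a finite cyclic covering $(s',\tau)\mapsto((s')^m,\tau)$, and we add the
disk $\{s'=0\}$ to it.

Doing this once for each component that occurs, we get a connected
complex surface $U$ and a holomorphic map $\Phi:U\to M$. The added disks
form a smooth divisor $D_U$, and
$\mathcal K_U+D_U=\Phi^*(\mathcal K_M+D)$. The lift extends to a
holomorphic map $\beta:Y\to U$ that is injective off a finite set. Its
image $C$ is a compact irreducible curve with normalization $Y$, and
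$C\not\subset D_U$. The arithmetic genus of $C$ is at least $g$. So the
adjunction formula, \eqref{logdeg} and \eqref{ample} give
\[
C\cdot C\ge2g-2-\mathcal K_U\cdot C
\ge2g-2-(\mathcal K_U+D_U)\cdot C>0.
\]

Let $\mathcal L$ be a line bundle on $U$, and filter its sections by
their order of vanishing along $C$. The $j$-th graded piece embeds in the
finite-dimensional space $H^0(Y,\beta^*(\mathcal L-jC))$. For large $j$
this bundle has negative degree, so the piece is zero. Since $U$ is
connected, no nonzero section vanishes to infinite order along $C$. The
lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lef}]
Since $\#Q\ge3$, we can write $M^\circ=\Lambda\backslash\D^2$ and
$U^\circ=S\backslash\D^2$, where $\D$ is the unit disk and $\Lambda$ acts
freely and properly by pairs of M\"obius maps. Let $J_\lambda$ be the
complex Jacobian of $\lambda\in\Lambda$. The series
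$\sum_\lambda|J_\lambda|^2$ converges locally uniformly, because $\D^2$
has finite Euclidean volume. For $\lambda\ne1$ we have $\lambda(0)\ne0$,
so $|J_\lambda(0)|<1$. Hence there is an integer $k\ge2$ with
\begin{equation}\label{dom}
\sum_{\lambda\ne1}|J_\lambda(0)|^k<1.
\end{equation}
For each left coset $\mu S$, the Poincar\'e series
\[
\theta_{\mu S}=\sum_{\lambda\in\mu S}\lambda^*(dz_1\wedge dz_2)^{\otimes k}
\]
is $S$-invariant. So it is a holomorphic section of
$k\mathcal K_{U^\circ}$.

These sections are linearly independent. Indeed, a nontrivial finite
linear relation has the form
$\sum_\lambda c(\lambda)\lambda^*(dz_1\wedge dz_2)^{\otimes k}=0$, where
$|c|$ attains a positive maximum at some $\mu\in\Lambda$. Pull the
relation back by $\mu^{-1}$ and evaluate it at $0$. This gives
$|c(\mu)|\le|c(\mu)|\sum_{\lambda\ne1}|J_\lambda(0)|^k$, against
\eqref{dom}.

Next, $|\theta_{\mu S}|^{2/k}$ is a volume density on $U^\circ$. Since
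$k\ge2$, it is at most $\sum_{\lambda\in\mu S}|J_\lambda|^2$ times
Euclidean volume. Its integral over $U^\circ$ is therefore at most the
volume of $\D^2$. Near a point of $D_U$, write
$\theta_{\mu S}=h\,(ds'\wedge d\tau)^{\otimes k}$. The function
$|h|^{2/k}$ is plurisubharmonic and integrable on $\{s'\ne0\}$. The mean
value inequality on polydisks of radius $|s'|/2$ in the first variable
and of fixed radius in the second gives $|h|^{2/k}=O(|s'|^{-2})$ locally.
So $(s')^kh$ is locally bounded, and $\theta_{\mu S}$ extends to a
section of $k(\mathcal K_U+D_U)$ over $U$.

Consequently $[\Lambda:S]\le\dim H^0(U,k(\mathcal K_U+D_U))$, which is
finite by Lemma \ref{finite}.
\end{proof}

\end{document}
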